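# Quenched complexity without replicas: the stable states of spherical spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical number of stationary points of mixed spherical spin glasses, with or without an external field, in the range of energies selected by an explicit stability condition. The quenched complexity is the Legendre transform of a constrained Crisanti–Sommers functional, and it is carried by local minima. Nothing is assumed about the pattern of replica symmetry breaking. For the $p$-spin model in a field, the result covers all energies between the ground state and the threshold, and there the quenched complexity is strictly below the annealed one.

---

*The computation of the number of metastable states of mean field spin glasses goes back to the beginning of the field* [1]. As Kent-Dobias and Kurchan go on to explain, the typical number is much harder to obtain than the average one. The average follows from the Kac–Rice formula and random matrix theory [2–4], but it can be dominated by rare landscapes. In their review [5], Ros and Fyodorov single out the derivation of quenched complexities without the replica trick as a major open problem. Here we solve it for spherical models, in the regime where stable minima are expected to dominate. The formula we prove was predicted in [1, 6, 7].

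## 1. The setting: isotropic landscapes and a variational problem

For $x\in\mathbb R^N$ with $|x|\le1$, let
$$H(x)=\frac1{\sqrt N}\sum_{p\ge1}\alpha_p\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \mathbb E[H(x)H(x')]=\frac{\xi(x\cdot x')}{N}.$$
The $J$'s are independent standard Gaussians, and the *mixture* $\xi(t)=\sum_p\alpha_p^2t^p$ has radius of convergence larger than one. The term $p=1$ is an external field. The landscape is $H$ restricted to the unit sphere. The energy of [5] is $-NH(\mathbf s/\sqrt N)$, so its minima at level $f$ are our maxima at level $e=-f$.

We assume $\xi''(1)>\xi'(1)$, since otherwise even the annealed complexity vanishes [8, 9]. In particular, $\xi$ has a term of degree at least three. A stationary point is *$\gamma$-gapped* if its spherical Hessian is at most $-\gamma$. An event holds *with exponentially high probability* (w.e.p.) if it fails with probability at most $e^{-cN}$, for some $c>0$ and all large $N$.

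### 1.1 A Crisanti–Sommers problem with bounded slope

For $0<y\le\infty$, let $\mathcal C_y$ be the set of continuous, positive, concave, non-increasing functions on $[0,1]$ with slope at least $-y$. Define
$$B_\varphi(t)=\frac12\Big[\xi'(0)\varphi(0)+\int_0^t\Big(\xi''\varphi+\frac1\varphi\Big)\Big],\qquad \Phi(y)=y\min_{\varphi\in\mathcal C_y}B_\varphi(1).\tag{1}$$
For finite $y$, every $\varphi\in\mathcal C_y$ has the form $\varphi(t)=\chi+\int_t^1\nu([0,s])\,ds$, where $\chi>0$ and $\nu$ is a measure of mass $y$ on $[0,1]$. The functional is strictly convex and diverges as $\chi\to0$ or $\chi\to\infty$. By compactness it has a unique minimizer $\varphi_y$, which is continuous in $y$. Put
$$G(t)=\xi'(t)-\int_0^t\varphi^{-2},\qquad g(t)=\int_t^1G.$$
The first variation of $B_\varphi(1)$ is $\frac12[G(1)\,\delta\chi+\int g\,d(\delta\nu)]$. Hence, at the minimizer,
$$G(1)=0,\qquad \operatorname{supp}\nu\subset\operatorname{argmin}g.\tag{2}$$
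Since $g$ is $C^2$,
$$G(t)=0\quad\text{and}\quad\varphi_y(t)^2\xi''(t)\le1\qquad\text{for }t\in(0,1)\cap\operatorname{argmin}g.\tag{3}$$

### 1.2 Known inputs

**(F1) Ground states** [10]; see also [11]. The maximum of $H$ on the sphere converges to $e_0=\min_{\mathcal C_\infty}B_\varphi(1)$. The minimizer $\varphi_\infty$ is unique. It is characterized by three conditions: $G(1)=0$, $g\ge0$, and $\nu$ is carried by $\{g=0\}$. These references assume faster decay of $\alpha_p$. That assumption is removed by truncating the series, since both sides of the formula converge under truncation.

Apply this to the mixture $\xi(t\,\cdot)$ and the function $\varphi_y(t\,\cdot)/t$, and write $B=B_{\varphi_y}$. Gaussian concentration and a grid of radii give, for every $\varepsilon>0$, w.e.p.
$$H(z)\le B(|z|^2)+\varepsilon\qquad\text{for all }|z|\le1.\tag{4}$$
If $q\in(0,1)$ minimizes $g$, then the rescaled function at $t=q$ satisfies the three conditions. Hence, w.e.p.,
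$$\max_{|z|^2=q}H(z)\ge B(q)-\varepsilon.\tag{5}$$

**(F2) Regularity and persistence.** There is a constant $C_0$ such that, w.e.p., $H$ and its first three derivatives are bounded by $C_0$ in operator norm on the unit ball; see [12]. Call this event $\mathcal R$.

Suppose a function $F$ on the sphere obeys such bounds, and that at $x$ it has gradient of small norm $\eta$ and Hessian $-M\le-\gamma$. By the inverse function theorem, $F$ has a $(\gamma-O(\eta))$-gapped maximum $x'$ at distance $O(\eta)$ from $x$, with
$$F(x')=F(x)+\tfrac12\nabla F(x)\cdot M^{-1}\nabla F(x)+O(\eta^3).\tag{6}$$
It is the only stationary point within a radius that depends only on $\gamma$ and $C_0$. In particular, $\gamma$-gapped maxima are uniformly separated.

**(F3) Random matrices** [13]. Let $\mathsf W$ be a GOE matrix of dimension $N-O(1)$ with off-diagonal variance $a/N$. Its spectral measure is $\varepsilon$-close to the semicircle law in Wasserstein distance, except with probability $e^{-cN^2}$. Also, $\|\mathsf W\|\le2\sqrt a+\varepsilon$ w.e.p.

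Write $\lambda_\chi=\chi^{-1}+a\chi$. If $\chi^2a<1$ and $b$ is an independent unit vector, then w.e.p. $|b\cdot(\lambda_\chi-\mathsf W)^{-1}b-\chi|\le\varepsilon$.

Let $\Omega(\lambda)$ be the semicircle average of $\log|\lambda-\cdot|$. This function is $C^1$. It is concave on each side of $[-2\sqrt a,2\sqrt a]$ and has second derivative $1/(2a)$ inside. For $\chi^2a\le1$, its tangent at $\lambda_\chi$ gives
$$\Omega(\lambda)\le\chi\lambda-\frac{a\chi^2}2-\log\chi-1+\frac{(\lambda-\lambda_\chi)^2}{4a}\,\mathbf 1_{\{\lambda<2\sqrt a\}}.\tag{7}$$

**(F4) Talagrand's positivity principle**, in the form of [14, Theorem 1]. For every $\varepsilon>0$ there is a random field $u$ on the sphere with the following properties. Conditionally on auxiliary parameters, it is centered Gaussian, with variance bounded independently of $N$. For any probability measure, two independent samples from its tilt by $e^u$ have overlap at most $-\varepsilon$ with averaged probability at most $\varepsilon$.

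## 2. The question: typical rather than average

For the minimizer $\varphi_y$, set
$$\chi=\varphi_y(1),\qquad\lambda=\frac1\chi+\chi\xi''(1),\qquad \Sigma_y=-\frac{y^2}2\min g\ \ge0,\qquad e_y=\frac{\Phi(y)-\Sigma_y}{y}.$$
We call $y$ **stable** if $\chi^2\xi''(1)<1$.

**Theorem.** *Let $y$ be stable and let $\varepsilon>0$. The following hold w.e.p.*

*(i) The sum of $e^{yNH(x)}$ over all stationary points $x$ is at most $e^{N(\Phi(y)+\varepsilon)}$.*

*(ii) There are at least $e^{N(\Sigma_y-\varepsilon)}$ local maxima with $|H(x)-e_y|\le\varepsilon$. If $\Sigma_y>0$, they can be taken $\gamma$-gapped, with $\gamma>0$ independent of $\varepsilon$, and with $|x\cdot\nabla H(x)-\lambda|\le\varepsilon$.*

Let $\mathcal N(I)$ count either the stationary points or the local maxima with $H\in I$. The Kac–Rice bound $\mathbb E\,\mathcal N(\mathbb R)\le e^{CN}$ gives uniform integrability of $N^{-1}\log(1+\mathcal N)$. The theorem therefore implies
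$$\Sigma_{\rm que}(e_y):=\lim_{\eta\downarrow0}\lim_{N\to\infty}\frac1N\,\mathbb E\log\big(1+\mathcal N([e_y-\eta,e_y+\eta])\big)=\Phi(y)-ye_y,\tag{8}$$
where the inner limit may be read as either $\liminf$ or $\limsup$. We show in Section 4 that $e_y=\Phi'(y)$.

*What was predicted.* Equation (8) is Monasson's Legendre relation [6] at zero temperature. It was derived with replicas by Cavagna, Garrahan and Giardina [7] for the $p$-spin model in a field. For general mixtures it is the supersymmetric solution of [1].

*What was proved.* Earlier rigorous results show that the annealed answer is correct in particular cases; see the survey [15].

- Subag [16] and Subag and Zeitouni [17] treat pure models without a field, with a precision finer than the exponential scale considered here.
- Moments match on the exponential scale for nearly pure mixtures near the ground state [12], and for counts at prescribed radial derivative [18].
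- Huang and Sellke [11] treat the ground state and its upper deviations in one-step replica symmetry breaking models.

For Ising spins, Boursier [19] identifies a related Legendre transform with the probability that atypically high TAP states exist. We know of no earlier proof, for spherical spin glasses, of a positive quenched complexity that differs from the annealed one.

*What we borrow.* The decomposition into bands around near-optimal points inside the ball is due to Subag [20], and was developed in [11]. Conditioning on a hierarchy of ancestors appears in [21, 22]. We also use Gaussian interpolation as in [23]. The new steps are the three lemmas below.

## 3. Techniques for counting typical states

### 3.1 Dealing with correlations: Kac–Rice along chains

Fix $0=q_0<q_1<\dots<q_k\le1$. Let $\hat\varphi\in\mathcal C_\infty$ be affine between these points. Put $\chi_j=\hat\varphi(q_j)$, and assume $\chi_j^2\xi''(q_j)\le1$ for $j\ge1$. Set $d_0=0$, and for $1\le j\le k$ set
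$$d_j=\xi'(q_j),\quad D_j=d_j-d_{j-1},\quad \Delta_j=q_j-q_{j-1},\quad y_j=\frac{\chi_{j-1}-\chi_j}{\Delta_j},\quad s_j=\frac{\chi_{j-1}\chi_jD_j}{\Delta_j}.$$
Let $c_j=y_j-y_{j+1}$, with $y_{k+1}=0$. By concavity, $c_j\le0$ for $j<k$, while $c_k\ge0$.

Let $\mathcal M$ be the manifold of tuples $(m_1,\dots,m_k)$ with $m_i\cdot m_j=q_{\min(i,j)}$. Write $V_j=\operatorname{span}(m_j,\dots,m_k)$ and $V=V_1$. Given $m_{j+1},\dots,m_k$, the admissible points $m_j$ form a round sphere, which we call its *fiber*. The tangent space of the fiber at $m_j$ is $V_j^\perp$.

A *chain* is a tuple in which every $m_j$ is a local maximum of $H$ on its fiber. Every chain solves
$$S:=\big(P_{V_j^\perp}\nabla H(m_j)\big)_{j\le k}=0,$$
where $P$ denotes orthogonal projection. Let $(m_j^*)$ be the basis of $V$ dual to $(m_j)$, and define
$$L=\sum_j\big[c_jH(m_j)+\chi_j\,m_j^*\cdot\nabla H(m_j)\big],\qquad\Theta=\sum_jc_jB_{\hat\varphi}(q_j)+\frac12\sum_j(s_j-1-\log s_j).$$
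Let $\bar{\mathbb P}$ be the law under which the tuple is uniform on $\mathcal M$, and $H$ is conditioned on $S=0$ and tilted by $e^{NL}$.

**Lemma 1.** *(a) Let $A$ be an event depending on the tuple and on the Gaussian disorder. For every $\varepsilon>0$ and large $N$,*
$$\mathbb E\Big[\mathbf 1_{\mathcal R}\sum_{\rm chains}e^{N\sum_jc_jH(m_j)}\,\mathbf 1_A\Big]\le e^{N(\Theta+\varepsilon)}\,\bar{\mathbb P}(A)+e^{-cN^2}.$$

*(b) Let $q_k=1$, and allow $m_k$ to be any stationary point. Then the same expectation without $\mathbf 1_A$ is at most $e^{N(\Theta+\Theta'+\varepsilon)}$, where*
$$\Theta'=\frac{\max_j(s_j-1)^2}{2\chi_k^2\,(\xi''(1)-\xi'(1))}.$$

*Proof.* We apply the Kac–Rice formula [24, Ch. 6] to $S$ on $\mathcal M$, using the product of the surface measures of the fibers. The squared radii of the fibers multiply to the Gram determinant $\prod_j\Delta_j$. The volume is therefore $N^{O(1)}\prod_j(2\pi e\Delta_j/N)^{N/2}$.

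In each direction of $V^\perp$, the $k$ components of $S$ have covariance $N^{-1}(d_{\min(i,j)})_{i,j}$, and $\det(d_{\min(i,j)})=\prod_jD_j$. The finitely many components within $V$ are independent of these. They are also non-degenerate, because for $p\ge3$ the polynomials $(m_i\cdot z)(m_j\cdot z)^{p-1}$ are linearly independent. Thus the density of $S$ at zero is
$$p_S(0)=N^{O(1)}\prod_j\Big(\frac N{2\pi D_j}\Big)^{N/2}.$$

The $j$-th equation involves only $m_j,\dots,m_k$, so the Jacobian is block triangular. Its diagonal blocks are the Hessians on the fibers. On $\{S=0\}$ we have $\nabla H(m_j)\in V_j$, so these blocks are
$$\nabla^2H(m_j)\big|_{V_j^\perp}-\lambda_j,\qquad\lambda_j=m_j^*\cdot\nabla H(m_j).$$
The compression of $\nabla^2H(m_j)$ to $V^\perp$ is a GOE matrix with $a=\xi''(q_j)$, independent of $S$. On $\mathcal R$ the weights and determinants are at most $e^{CN}$, so atypical spectral measures contribute at most $e^{-cN^2}$.

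For typical spectral measures, interlacing and truncation of the logarithm from below bound the absolute value of the $j$-th determinant by $e^{N(\Omega(\lambda_j)+\varepsilon')}$. Local maximality forces $\lambda_j\ge2\sqrt{\xi''(q_j)}-\varepsilon'$. Here $\varepsilon'$ is arbitrarily small, so (7) applies without its last term, up to an arbitrarily small error.

A centered Gaussian density is largest at zero. Hence, for any centered $L$ jointly Gaussian with $S$,
$$\mathbb E[e^{NL}\mid S=0]\,p_S(0)\le e^{N^2\operatorname{Var}L/2}\,p_S(0).\tag{9}$$
With $t_j=\chi_j^2D_j/\Delta_j$, this proves (a) with $\Theta$ replaced by
$$-\frac12\sum_j\big[1+\log t_j+\chi_j^2\xi''(q_j)\big]+\frac N2\operatorname{Var}L.\tag{10}$$

It remains to evaluate (10). Differentiating the covariance gives
$$N\operatorname{Var}L=\sum_{i,j}c_ic_j\xi(q_{\min(i,j)})+2\sum_jc_j\chi_jd_j+\sum_{i,j}\chi_i\chi_j(m_i^*\cdot m_j^*)d_{\min(i,j)}+\sum_j\chi_j^2\xi''(q_j).$$
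The inverse Gram matrix $(m_i^*\cdot m_j^*)$ has quadratic form $\sum_j(z_j-z_{j-1})^2/\Delta_j$, with $z_0=0$. By summation by parts, the first three sums are respectively
$$\sum_jy_j^2\big(\xi(q_j)-\xi(q_{j-1})\big),\qquad2\sum_jy_j(\chi_jD_j-y_j\Delta_jd_{j-1}),\qquad\sum_j(t_j+y_j^2\Delta_jd_{j-1}).$$
Now use $t_j+y_j\chi_jD_j=s_j$ and $t_j=s_j\chi_j/\chi_{j-1}$. Then (10) becomes
$$\frac12\sum_j\Big[y_j^2\big(\xi(q_j)-\xi(q_{j-1})-\Delta_jd_{j-1}\big)+y_j\chi_jD_j+\log\frac{\chi_{j-1}}{\chi_j}\Big]+\frac12\sum_j(s_j-1-\log s_j).$$
Half of the $j$-th bracket equals $y_j(B_{\hat\varphi}(q_j)-B_{\hat\varphi}(q_{j-1}))$ for $j\ge2$, and $y_1B_{\hat\varphi}(q_1)$ for $j=1$. The total is $\Theta$.

For (b), we keep the last term of (7) at $j=k$. Let $a=\xi''(1)$ and $Y=m_k\cdot\nabla H(m_k)$, and write
$$e^{N(Y-\lambda_{\chi_k})^2/(4a)}=\sqrt{Na/\pi}\int e^{Nz(Y-\lambda_{\chi_k})-Naz^2}\,dz.$$
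Apply (9) to $L+zY$ and integrate over $z$. Since $N\operatorname{Var}Y=\xi'(1)+a<2a$, the exponent increases by $b^2/[2(a-\xi'(1))]$, where
$$b=N\operatorname{Cov}(Y,L)-\lambda_{\chi_k}=\sum_jc_jq_jd_j+\chi_kd_k-\frac1{\chi_k}=\sum_j(s_j-1)\Big(\frac{q_j}{\chi_j}-\frac{q_{j-1}}{\chi_{j-1}}\Big).$$
The sequence $q_j/\chi_j$ increases from $0$ to $1/\chi_k$, which gives (b). ∎

When $k=1$, $q_1=1$ and $s_1=1$, the law $\bar{\mathbb P}$ is simple, because $L$ is independent of $S$. The energy and the radial derivative have variances $O(1/N)$ and means
$$y_1\xi(1)+\chi_1\xi'(1)\qquad\text{and}\qquad\chi_1^{-1}+\chi_1\xi''(1).\tag{11}$$
The spherical Hessian is a GOE matrix minus the radial derivative.

### 3.2 When the average is typical: deformation to a ground state

Let $Z(F)$ denote the sum of $e^{yNF(x)}$ over the local maxima $x$ of $F$. The next lemma takes the place of a second moment computation. We deform the mixture until the maxima being counted become ground states, whose existence is known from (F1).

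**Lemma 2.** *Let $\varphi(t)=\chi+y(1-t)$ with $\chi,y>0$, and let $\Lambda(t)=\int_0^t\!\int_0^s\varphi^{-2}$. Suppose that*
$$\xi<\Lambda\text{ on }(0,1],\qquad\xi'(1)=\Lambda'(1),\qquad\chi^2\xi''(1)<1.$$
*Then for every $\varepsilon>0$, w.e.p. $Z(H)\ge e^{N(yB_\varphi(1)-\varepsilon)}$.*

*Proof. The deformation.* We have
$$\Lambda(t)=\frac1{y^2}\sum_{p\ge2}\frac{t^p}{p\,(1+\chi/y)^p},$$
so all its coefficients of degree at least two are positive. Let $n\ge2$ be the order of vanishing of $\Lambda-\xi$ at zero. For small $\eta>0$, the function
$$\xi_1(t)=\Lambda(t)-\eta\,t^n(1-t)^2$$
is a mixture. The difference $\zeta=\xi_1-\xi$ satisfies $\zeta\ge0$ on $[0,1]$ and $\zeta'(1)=0$.

For $\theta\in[0,1]$, let $H_\theta$ have mixture $\xi_\theta=\xi+\theta\zeta$. Let $\Psi_\theta$ be the value of $yB_\varphi(1)$ for this mixture, so that
$$\Psi_\theta=\Psi_0+\tfrac12\theta y^2\zeta(1).$$
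At $\theta=1$ we have $G(1)=0$, $g(t)=\eta t^n(1-t)^2$ and $\nu=y\delta_0$. By (F1), $\varphi$ is the ground-state minimizer for $\xi_1$. The global maximum alone therefore gives $Z(H_1)\ge e^{N(\Psi_1-\varepsilon')}$ w.e.p., for every $\varepsilon'>0$.

Along the deformation $s_1=1$, and $\chi^2\xi_\theta''(1)$ stays bounded away from one. By Lemma 1(a), (11) and Markov's inequality, there are $\gamma,c_0>0$, independent of $\theta$, such that w.e.p.
$$\text{the maxima that are not $\gamma$-gapped contribute at most }e^{N(\Psi_\theta-c_0)}\text{ to }Z(H_\theta).\tag{12}$$

*One step.* Let $1/\delta$ be a large integer. Couple the two fields as
$$H_\theta=F+\sqrt\delta f_0,\qquad H_{\theta+\delta}=F+\sqrt\delta f_1,$$
where $F,f_0,f_1$ are independent, with mixtures $(1-\theta-\delta)\xi+\theta\xi_1$, $\xi$ and $\xi_1$. All three are regular w.e.p. The constants $C$ and the implied constants below do not depend on $\delta$ or $\theta$.

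Let $\mathcal X$ be the set of $\gamma/2$-gapped maxima of $F$, with Hessians $-M_x$. By (F2), the points $x\in\mathcal X$ continue to distinct local maxima $x^{(i)}$ of $F+\sqrt\delta f_i$. Conversely, every $\gamma$-gapped maximum of $F+\sqrt\delta f_i$ arises in this way. Let $Z_i$ be the total weight of the points $x^{(i)}$. By (6), the energy of $x^{(i)}$ is
$$F(x)+\sqrt\delta f_i(x)+\frac\delta2\,\nabla f_i(x)\cdot M_x^{-1}\nabla f_i(x)+O(\delta^{3/2}).$$

Given $F$, the quadratic form has mean $\xi'(1)N^{-1}\operatorname{tr}M_x^{-1}$. This mean is the same for $i=0$ and $i=1$, because $\zeta'(1)=0$. Put
$$w_x=\exp\Big(yNF(x)+\frac{y\delta}2\,\xi'(1)\operatorname{tr}M_x^{-1}\Big).$$
By Bernstein's inequality, the quadratic form deviates from its mean by more than $\delta^{1/5}$ with probability at most $2e^{-N\delta^{2/5}/C}$. By Markov's inequality, w.e.p. the deviating points carry at most a fraction $e^{-N\delta^{2/5}/(2C)}$ of $\sum_xw_x$.

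Both the true weights and the weights $w_xe^{yN\sqrt\delta f_i(x)}$ lie within a factor $e^{CN\sqrt\delta}$ of $w_x$. Since $\delta^{2/5}\gg\sqrt\delta$, the deviating points are negligible in both sums. Thus, w.e.p.,
$$Z_i=e^{O(N\delta^{6/5})}\,\tilde Z_i,\qquad\tilde Z_i=\sum_{x\in\mathcal X}w_x\,e^{yN\sqrt\delta f_i(x)}.\tag{13}$$

Now fix $F$ with $\mathcal X\ne\emptyset$. Interpolate between $\tilde Z_0$ and $\tilde Z_1$ using the field $\sqrt s f_1+\sqrt{1-s}f_0$. Add to the exponent the field $u$ of (F4), which changes the expected logarithm by $O(1)$. By Gaussian integration by parts, the $s$-derivative of the expected logarithm is
$$\tfrac12Ny^2\delta\,\big[\zeta(1)-\mathbb E\langle\zeta(x\cdot x')\rangle\big],$$
where $\langle\cdot\rangle$ is the Gibbs average. Since $\zeta\ge0$ on $[0,1]$, (F4) gives
$$\mathbb E[\log\tilde Z_1-\log\tilde Z_0\mid F]\le N(\Psi_{\theta+\delta}-\Psi_\theta)+o(N),$$
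uniformly in $F$. Gaussian concentration of $\log\tilde Z_i$ given $F$, together with (13), shows that w.e.p.
$$Z(H_\theta)\ge Z_0\ge Z_1\,e^{-N(\Psi_{\theta+\delta}-\Psi_\theta)-CN\delta^{6/5}}.\tag{14}$$

*Iteration.* Suppose that w.e.p. $Z(H_{\theta+\delta})\ge e^{N(\Psi_{\theta+\delta}-\varepsilon')}$, with $\varepsilon'\le c_0/2$. By (12), $Z_1\ge\frac12Z(H_{\theta+\delta})$ w.e.p. Then (14) gives the same statement at $\theta$, with $\varepsilon'$ increased by $O(\delta^{6/5})$. After $1/\delta$ steps the total loss is $O(\delta^{1/5})$. Taking $\delta$ and the initial $\varepsilon'$ small keeps the error below $\min(\varepsilon,c_0/2)$ throughout. ∎

### 3.3 Dealing with isolated eigenvalues: from a band to the sphere

Let $y$ be stable with $\Sigma_y>0$, and let $q<1$ be the largest minimizer of $g$. In this subsection we assume $q>0$. By (2), $\varphi_y$ has slope $-y$ on $[q,1]$. Write
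$$\ell=1-q,\qquad\psi=\varphi_y(q)=\chi+y\ell,\qquad a=\xi''(q),\qquad a'=\xi'''(q),\qquad\bar a=\xi''(1).$$
From $G(q)=G(1)=0$ we get
$$D:=\xi'(1)-\xi'(q)=\frac\ell{\chi\psi},\qquad yD=\frac1\chi-\frac1\psi.\tag{15}$$
By (3), $\psi^2a\le1$. Define
$$\lambda_0=\psi^{-1}+a\psi,\qquad\kappa=2a'\psi+2y(\psi^{-2}-a).$$
A point $m$ with $|m|^2=q$ is an *$\varepsilon$-center* if
$$|H(m)-B(q)|\le\varepsilon,\qquad|\nabla H(m)-\lambda_0m|\le\varepsilon,\qquad\nabla^2H(m)\le\lambda_0+\varepsilon+\kappa\,mm^{\mathsf T}.\tag{16}$$

*A maximizer $m$ of $H$ on $\{|z|^2=q\}$ is w.e.p. an $\varepsilon$-center.* To see this, expand
$$2B'(t)=\lambda_0+a'\psi(t-q)+(a-\psi^{-2})(\varphi_y(t)-\psi)+O((t-q)^2).$$
We have $\varphi_y(t)-\psi\le y(q-t)$, with equality for $t\ge q$. Integrating on each side of $q$ gives $B(t)\le\Pi(t)+C|t-q|^3$, where
$$\Pi(t)=B(q)+\frac{\lambda_0}2(t-q)+\frac\kappa8(t-q)^2.$$
Use (4) and (5) with error $\varepsilon_1$. From $m$ to $m+w$, the function $H(z)-\Pi(|z|^2)$ then increases by at most $2\varepsilon_1+C|w|^3$. On $\mathcal R$, Taylor's formula bounds its gradient at $m$ by $C\varepsilon_1^{1/2}$, and its Hessian from above by $C\varepsilon_1^{1/3}$. For small $\varepsilon_1$, this is (16).

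Let $V$ be a fixed subspace of dimension $k$. For $v\in V$ and $\sigma\in V^\perp$, write
$$H(v+\sigma)=H(v)+\nabla H(v)\cdot\sigma+K(v+\sigma).$$
The field $K$ is independent of the data $\mathcal F_V=(H(v),\nabla H(v))_{v\in V}$. Its covariance is $N^{-1}\Xi(v\cdot v',\sigma\cdot\sigma')$, where
$$\Xi(u,s)=\xi(u+s)-\xi(u)-\xi'(u)s.$$

Let $\mathcal G_\varepsilon$ be the event that $H$ has at least $e^{N(\Sigma_y-C\varepsilon)}$ maxima that are $\gamma$-gapped and have energy and radial derivative within $C\varepsilon$ of $e_y$ and $\lambda$.

**Lemma 3.** *There are $C,\gamma>0$, and for every small $\varepsilon>0$ there is $c>0$, all independent of $k$, with the following property. Fix $V$, a point $m\in V$ with $|m|^2=q$, and any value of $\mathcal F_V$ with $\nabla H(m)\in V$. Then, for $N\ge N_0(k,\varepsilon)$,*
$$\mathbb P\big(\mathcal R\text{ holds, $m$ is an $\varepsilon$-center, and }\mathcal G_\varepsilon\text{ fails}\,\big|\,\mathcal F_V\big)\le e^{-cN}.$$

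*Proof.* We may assume that the data obey the bounds of $\mathcal R$. Estimates that are uniform over vectors in a space of dimension $O(k)$ follow from finite nets. These affect only prefactors, so $c$ does not depend on $k$.

*Step 1: stability of the center.* For $v\in V$, let $b_v=P_{V^\perp}\nabla^2H(m)v$, which is determined by $\mathcal F_V$. The compression $\mathsf W$ of $\nabla^2H(m)$ to $V^\perp$ is an independent GOE matrix with parameter $a$.

Since $\chi<\psi\le a^{-1/2}$, we have $\omega:=\chi^{-1}+a\chi\ge\lambda_0$. Test (16) on the vector $v+(\omega-\mathsf W)^{-1}b_v$ and use (F3). Outside an event of probability $e^{-cN}$, this gives
$$v\cdot\nabla^2H(m)v+\chi|b_v|^2\le(\lambda_0+C\varepsilon)|v|^2+\kappa(m\cdot v)^2\qquad(v\in V).\tag{17}$$
This is a property of $\mathcal F_V$, as are the first two conditions of (16). We may therefore assume all three.

*Step 2: maxima on the band.* Consider $\sigma\mapsto K(m+\sigma)$ on the sphere $|\sigma|^2=\ell$ of $V^\perp$. After rescaling to the unit sphere, its mixture is $\Xi(q,\ell t)$. The change of dimension from $N$ to $N-k$ has no effect on the exponential scale.

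Take the function $\varphi(t)=\chi/\ell+y(1-t)$ in Lemma 2. Then
$$\Lambda(t)-\Xi(q,\ell t)=g(q+\ell t)-g(q)>0\qquad(0<t\le1).$$
The other two hypotheses follow from $G(1)=0$ and stability. Hence, for every $\varepsilon'>0$, the band maxima w.e.p. satisfy
$$\sum e^{yNK}\ge e^{N(\Psi-\varepsilon')},\qquad\Psi=\tfrac12\big[y^2\Xi(q,\ell)+y\chi D+\log(\psi/\chi)\big].\tag{18}$$

*Step 3: typical band maxima.* Let $x=m+\sigma$. Split $x^\perp=T\oplus W$, where $W=(V\oplus\mathbb R\sigma)^\perp$. Every $t\in T$ has the form
$$t=t_\perp+\beta\Big(\frac mq-\frac\sigma\ell\Big),\qquad t_\perp\in V\cap m^\perp.$$
Its projection $t_V$ on $V$ satisfies $|t_V|^2=|t_\perp|^2+\beta^2/q$, and $|t|^2=|t_V|^2+\beta^2/\ell$.

Apply Lemma 1(a) to the band, with chains of length one. Under $\bar{\mathbb P}$, the point $\sigma$ is uniform, $K$ is conditioned on $P_W\nabla K(x)=0$, and $K$ acquires the mean
$$\mu(z)=\Big(y\,\Xi+\frac\chi\ell\,s\,\partial_s\Xi\Big)(u,s),\qquad u=z\cdot m,\quad s=z\cdot\sigma.$$
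Using (15), we find
$$\mu(x)=y\Xi(q,\ell)+\chi D,\qquad\nabla\mu(x)=\lambda x-\lambda_0m,\qquad t\cdot\nabla^2\mu(x)t=\beta^2\Big(ya+\frac{2\chi a}\ell-\psi a'\Big).\tag{19}$$
Direct integration gives $y^2g(q)=y^2\Xi(q,\ell)+y\chi D-\log(\psi/\chi)$. Also $\Phi(y)=yB(q)+\Psi$. Therefore
$$\Psi-y\mu(x)=\Sigma_y,\qquad B(q)+\mu(x)=e_y.\tag{20}$$

For a unit vector $w\in W$, the field $w\cdot\nabla K$ on $V\oplus\mathbb R\sigma$ has covariance $N^{-1}\partial_s\Xi$. Differentiate along $t$ and condition on the field vanishing at $x$. This shows that the coordinates of $P_W\nabla^2K(x)t$ are independent and centered, with variance $\Gamma(t)/N$, where
$$\Gamma(t)=\bar a|t|^2-a|t_V|^2-\beta^2\big(a'+a^2/D\big).$$
They are independent of the block $\nabla^2K(x)|_W$, which is a GOE matrix with parameter $\bar a$. Put
$$M=\lambda-\nabla^2K(x)|_W,\qquad h_t=P_W\nabla^2H(x)t=P_Wb_{t_V}+P_W\nabla^2K(x)t.$$

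Call a band maximum *typical* if the following hold.

1. The value and the first two derivatives of $K$ at $x$, restricted to $V\oplus\mathbb R\sigma$, are within $\varepsilon$ of those of $\mu$.
2. For all unit $v\in V$, both $|\sigma\cdot b_v|$ and $|\nabla^3H(m)[\sigma,v,v]|$ are at most $\varepsilon$.
3. $M\ge\frac12(\lambda-2\sqrt{\bar a})$, and $h_t\cdot M^{-1}h_t\le\chi\big(|b_{t_V}|^2+\Gamma(t)\big)+\varepsilon$ for all unit $t\in T$.

These conditions fail with $\bar{\mathbb P}$-probability at most $e^{-c_1N}$. This follows from Gaussian tails, concentration on the sphere, and (F3), respectively. By Lemma 1(a) and Markov's inequality, on $\mathcal R$ the atypical maxima w.e.p. have total weight at most $e^{N(\Psi-c_1/2)}$. Take $\varepsilon'<\min(\varepsilon,c_1/4)$ in (18). By (20), there are then w.e.p. at least $e^{N(\Sigma_y-C\varepsilon)}$ typical band maxima.

*Step 4: stability on the whole sphere.* At a typical point, (16), (19) and (20) give
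$$H(x)=e_y+O(\varepsilon),\qquad\nabla H(x)=\lambda x+O(\varepsilon).$$
So $x$ is nearly stationary on the whole sphere. It remains to exclude an unstable direction involving $T$.

Let $\mathcal S(t)=t\cdot\nabla^2H(x)t-\lambda|t|^2+h_t\cdot M^{-1}h_t$ be the Schur complement of the $W$ block. By (17), (19) and typicality, up to an error $C\varepsilon|t|^2$,
$$\mathcal S(t)\le\lambda_0|t_V|^2+\kappa\beta^2-\lambda|t|^2+\beta^2\Big(ya+\frac{2\chi a}\ell-\psi a'\Big)+\chi\Gamma(t).$$
Put $\rho=\chi\psi a$. By (15), the right-hand side equals
$$-y(D-\ell a)|t_\perp|^2-y\beta^2\Big[U+\frac{(1-\rho)^2}{\psi(\psi-\chi)}-\frac2{\psi^2}\Big],\qquad U=\frac{D-\ell a}q+\frac D\ell+a-\ell a'.\tag{21}$$
Here $D>\ell a$, because $\xi''$ is strictly increasing.

Under the unconditioned law of $K$, the quantity $U$ is $N$ times the variance of $(m/q-\sigma/\ell)\cdot\nabla K(x)$. In the same units, $\sigma\cdot\nabla K(x)/\ell$ has variance $D/\ell+\bar a$, and the covariance of the two is $-(D/\ell+a)$. The Cauchy–Schwarz inequality and stability give
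$$U\ge\frac{(D/\ell+a)^2}{D/\ell+\bar a}>\frac{(D/\ell+a)^2}{D/\ell+\chi^{-2}}=\frac{(1+\rho)^2}{\psi(\psi+\chi)}.$$
A second application of Cauchy–Schwarz gives
$$\frac{(1+\rho)^2}{\psi+\chi}+\frac{(1-\rho)^2}{\psi-\chi}\ge\frac2\psi.$$
Hence the bracket in (21) is strictly positive.

For small $\varepsilon$ we obtain $\mathcal S(t)\le-c_2|t|^2$, with $c_2>0$ independent of $\varepsilon$ and $k$. The matrix $M$ is bounded below, and the off-diagonal block is bounded on $\mathcal R$. So the spherical Hessian at $x$ is at most $-2\gamma$, for some $\gamma>0$ independent of $\varepsilon$ and $k$.

By (F2), a $\gamma$-gapped maximum of $H$ lies within $O(\varepsilon)$ of $x$. Typical band maxima are themselves uniformly gapped on the band, so they are separated by a distance independent of $\varepsilon$. The resulting maxima of $H$ are therefore distinct. ∎

## 4. The quenched complexity: proof and consequences

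Fix a stable $y$, and let $\tau$ be either $1$ or a minimizer of $g$ in $(0,1)$. Let $\mathcal T=\{0,\tau\}\cup([0,\tau]\cap\operatorname{argmin}g)$. Given $\delta>0$, choose $0=q_0<\dots<q_k=\tau$ in $\mathcal T$ so that each interval $(q_{j-1},q_j)$ either has length at most $\delta$ or is disjoint from $\mathcal T$. Let $\hat\varphi$ interpolate $\varphi_y$ linearly at these points.

By (2), (3) and stability, Lemma 1 applies, and $D_j=\int_{q_{j-1}}^{q_j}\varphi_y^{-2}$. On intervals disjoint from $\mathcal T$, the function $\varphi_y$ is affine, so $s_j=1$. On the others, $s_j=1+O(\Delta_j)$. Moreover, $\|\hat\varphi-\varphi_y\|_\infty\le y\delta$ and $\sum_j|c_j|\le2y$. Hence
$$\Theta=\sum_jc_jB(q_j)+O(\delta),\qquad\Theta'=O(\delta^2).\tag{22}$$

Any point $m_k$ can be completed to a tuple by choosing $m_{k-1},\dots,m_1$ successively as global maximizers on their fibers.

**On the upper bound.** Take $\tau=1$, and complete every stationary point $x=m_k$ in this way. Since $c_j\le0$ for $j<k$ and $c_k\le y$, the bound (4) gives
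$$yH(x)-\sum_jc_jH(m_j)\le yB(1)-\sum_jc_jB(q_j)+2y\varepsilon.$$
Now sum over $x$, and apply Lemma 1(b), Markov's inequality and (22). W.e.p.,
$$\sum_xe^{yNH(x)}\le e^{N(yB(1)+O(\delta+\varepsilon))}.$$
Since $yB(1)=\Phi(y)$, this proves part (i) of the theorem.

**On the lower bound.** If $\Sigma_y=0$, then $g\ge0$. By (F1), $e_y=e_0$, and the global maximum suffices. Otherwise, let $q<1$ be the largest minimizer of $g$.

If $q=0$, then $\xi'(0)=0$, the function $\varphi_y$ is affine, and $\Lambda-\xi=g-g(0)$. So Lemma 2 applies to $H$ itself. The means in (11) are $e_y$ and $\lambda$. By Lemma 1(a), the maxima with a different energy or radial derivative, or without a gap, carry an exponentially small share of the weight. This proves (ii) in this case.

If $q>0$, take $\tau=q$. Let $A$ be the event that $\mathcal R$ holds, $m_k$ is an $\varepsilon$-center, and $\mathcal G_\varepsilon$ fails. Both $S$ and $L$ are functions of $\mathcal F_V$. Under $\bar{\mathbb P}$, the field $K$ therefore keeps its law and remains independent of $\mathcal F_V$. Lemma 3 gives $\bar{\mathbb P}(A)\le e^{-cN}$, with $c$ independent of $\delta$.

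Complete a global maximizer on $\{|z|^2=q\}$ to a chain. W.e.p. this maximizer is an $\varepsilon$-center. By (4) and (5), used with error $\delta$, the chain also satisfies
$$\sum_jc_jH(m_j)\ge\sum_jc_jB(q_j)-2y\delta.$$
If $\mathcal R$ holds and $\mathcal G_\varepsilon$ fails, this chain lies in $A$. By Markov's inequality, Lemma 1(a) and (22), the probability of this is at most $e^{N(O(\delta)-c)}$. Choosing $\delta$ small proves (ii). ∎

**On the range of energies.** Stable values of $y$ form an open set. For stable $y$ and $y'$, the theorem gives
$$\Phi(y')\ge\Sigma_y+y'e_y=\Phi(y)+(y'-y)e_y.\tag{23}$$
Thus $e_y$ is non-decreasing on this set. It is also continuous, so $e_y=\Phi'(y)$.

Suppose the ground state is stable, meaning that $\varphi_\infty(1)^2\xi''(1)<1$. Then $g>0$ on some interval $(1-\eta,1)$, so $\varphi_\infty$ has a finite final slope $-y_*$. We have $y_*>0$, because a constant minimizer would have $\chi^2\xi'(1)=1$.

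Let $(y_{\rm th},y_*]$ be the largest interval of stable values ending at $y_*$. For $y<y_*$, uniqueness in (F1) forces $\Sigma_y>0$, and then (23) gives $e_y<e_0$. As $y\downarrow0$ we have $\chi^2\to1/\xi'(1)$, so $y_{\rm th}>0$. Therefore (8) determines the quenched complexity on a whole interval $(e_{\rm th},e_0]$ of positive length. At its lower end, $\chi^2\xi''(1)=1$ and the spectral gap closes.

**On the $p$-spin model in a field.** Let $\xi(t)=r^2t+t^p$, with $p\ge3$ and $0<r^2<p(p-2)$. This covers every nonzero field below the topology trivialization transition. The derivative $G'$ has the sign of $\varphi-(\xi'')^{-1/2}$, which is strictly concave.

The ground state is stable. Indeed, $\varphi_\infty$ is not constant, since that would give $g''(1)<0$. So $g$ vanishes at some $q<1$, and $q>0$ because $G(0)>0$. By Rolle's theorem, $G'$ has two zeros in $(q,1)$. Strict concavity then gives $G'(1)<0$.

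Now let $y\in(y_{\rm th},y_*]$, and let $q\in(0,1)$ minimize $g$. Since $G'(q)\le0$ and $\int_q^1G'=0$, strict concavity forces $G'<0$ on $(0,q)$. So there is no minimizer below $q$, and $\nu=y\delta_q$. The solution is explicit in $q$:
$$\psi=\sqrt{\frac q{r^2+pq^{p-1}}},\qquad\chi=\frac{1-q}{p(1-q^{p-1})\psi},\qquad y=\frac{\psi-\chi}{1-q}.$$
With $\Xi=1-q^p-pq^{p-1}(1-q)$,
$$e_y=\frac1\psi+y\,\Xi,\qquad\Sigma_{\rm que}(e_y)=\frac12\Big[\log\frac\psi\chi-1+\frac\chi\psi-y^2\,\Xi\Big].\tag{24}$$
This is the zero-temperature prediction of [7]. For instance, setting $\chi^2p(p-1)=1$ gives
$$e_{\rm th}=2\sqrt{\frac{p-1}p}\Big(1+\frac{p-1}{2p}r^2\Big)+o(r^2),$$
which is Eq. (26) of [7] in our normalization.

*Deterministic fields.* The same result holds when the Gaussian field $u\cdot x$ is replaced by $rx_1$. The lower bound transfers by (F2) and rotation invariance, since $|u|$ concentrates at $r$. The bound (4) transfers because the maximum is Lipschitz in $u$.

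In Lemma 1(b), the law of $u$ enters only through the Gaussian integral estimated by (9). Given $u$, the logarithm of that integral is a quadratic polynomial in $u$ with coefficients $O(N)$. Changing $|u|$ by at most $1/N$ therefore changes the integral by a bounded factor. The event $|u|\in[r,r+1/N]$ has probability $N^{-O(1)}$. So the bound holds for $u$ uniform on the sphere of radius $r$, and hence for the field $rx_1$.

**On the gap between quenched and annealed.** For the deterministic field and every $e\in(e_{\rm th},e_0)$,
$$\liminf_{N\to\infty}\frac1N\log\mathbb E\,\mathcal N([e,\infty))>\Sigma_{\rm que}(e).\tag{25}$$

To prove this, use Euler's identity $x\cdot\nabla H=pH-(p-1)rx_1$. Formula (24) gives $pe_y-\lambda=(p-1)r^2\psi$. The gapped maxima of the theorem therefore have $x_1=r\psi+O(\varepsilon)$.

Shift the coupling $J_{1\dots1}$ by $\delta\sqrt N$. By (F2) these maxima survive, and their energies rise by $\delta(r\psi)^p+O(\delta^2+\varepsilon)$. An event that is likely after the shift has probability at least $e^{-N\delta^2/2-o(N)}$ before it.

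So at $e=e_y+\frac12\delta(r\psi)^p$, the left side of (25) is at least $\Sigma_y-\delta^2/2$. By part (i) of the theorem, the right side is at most $\Sigma_y-\frac12y\delta(r\psi)^p$. For small $\delta$ the inequality is strict. The constants are uniform for $y$ in compact subsets of $(y_{\rm th},y_*)$, so by continuity every $e\in(e_{\rm th},e_0)$ is reached.

## 5. Open challenges: marginal states, and beyond

Both bounds rely on the stability condition. The theorem says nothing about energies at which saddles or marginal states dominate. For a mixture whose ground state is itself marginal, there may be no stable $y$ at all. In that regime the replica solution breaks supersymmetry and involves further order parameters [1], and its proof remains open. The same is true of complexities at an arbitrary prescribed overlap with a signal [25].

The argument uses the Parisi formula for the ground state as its only deep input. It would be interesting to know whether the same approach counts TAP states at positive temperature, or minima in the non-Gaussian models discussed in [5].
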